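# From point scatterers to Sinai billiards: GOE statistics for randomly placed hard disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet Laplacian on a fixed rectangular torus from which $N$ randomly placed disks of radius $R$ have been removed. Numerical work on the s-wave approximation has suggested that GOE statistics emerges as $N$ grows. We prove this for the exact billiard and for typical individual configurations. The number of disks may lie between a power of $\log k$ and a small power of the wave number $k$, and $kR$ may lie anywhere between $\exp(-N^c)$ and $N^c$. This range includes semiclassical limits in which the disks are much larger than the wavelength. Nothing is assumed about the level statistics of the empty torus.

## 1 Introduction

A classically chaotic billiard is expected to have the level statistics of the Gaussian orthogonal ensemble (GOE) at high energy [2]. Periodic orbit theory supports this conjecture [3], but has not led to a proof.

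Dahlqvist [1] approached the question from the side of disorder. He placed $N$ disks at random on a torus and kept only s-wave scattering, so that the levels are the zeros of an $N\times N$ determinant. His numerical spectra moved towards GOE as $N$ increased. Similar evidence was found in [4].

A single point scatterer is believed to give intermediate statistics [5, 6]. Rigorous work has dealt with spacings for one scatterer [7, 8] and with eigenfunctions for many [9]. GOE statistics has recently been proved for random regular graphs [10, 11] and for weakly disordered Anderson models in dimensions $d\ge3$ [12]. We have not found a proof for Dahlqvist's ensemble in the literature.

Here we prove his conjecture in a joint limit of many disks and high energy, and we remove the s-wave approximation. There are two main obstacles. A large disk is a strong perturbation of growing rank. It also carries only two random coordinates, so the phases of the plane waves at its centre are far from independent.

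Let the torus have fixed sides $a,b$ with $ab=4\pi$, which makes the mean level density of $-\nabla^2$ equal to one. The centres $r_1,\dots,r_N$ are independent and uniform. Let $\lambda_1\le\lambda_2\le\dots$ be the Dirichlet eigenvalues outside the disks, and put $\Pi_u=\sum_j\delta_{\lambda_j-u}$. We write $\mathrm{Sine}_1$ for the bulk limit of the GOE at unit density.

**Theorem.** *There is an absolute constant $c>0$ with the following property. Let $k\to\infty$, with*
$$(\log k)^{1/c}\le N\le k^c,\qquad e^{-N^c}\le kR\le N^c,\qquad N^{-c}\le\alpha\le1,$$
*and put $I=[k^2,(1+\alpha)k^2]$. For every bounded, vaguely continuous functional $f$,*
$$\frac1{|I|}\int_I f(\Pi_u)\,du\longrightarrow \mathbb E f(\mathrm{Sine}_1)\tag{1}$$
*in probability over the centres. The empirical distribution of the spacings $\lambda_{j+1}-\lambda_j$ in $I$ converges weakly, in probability, to the GOE spacing law.*

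The theorem covers every fixed value of $kR$, and also the sequence $kR\propto N^{-1/2}$ considered in [1]. Taking $N=\lfloor k^c\rfloor$ and $kR=N^c$ gives dispersing billiards whose disks are a power of $k$ larger than the wavelength.

We shall identify the limit through the loop equations of Bourgade and Huang [13], as was done for graphs in [11]. We obtain these equations by moving a disk. Deriving level statistics from a motion through the ensemble is an idea of Dyson [14], applied to impurities in [15]. Our resolvent estimates use the method of characteristics [16] and a two-resolvent estimate in the spirit of [17]. The main new step, Lemma 5, shows that the forces on a few tagged disks acquire the GOE covariance when further disks are added.

Section 2 reduces the billiard to a finite matrix. Section 3 controls its level density on short scales. Section 4 derives the loop equations and completes the proof.

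## 2 The spectral determinant

### 2.1 A finite model

Put
$$\nu=N^c,\quad L=\lceil\nu^3\rceil,\quad K=N^{1/10000},\quad M=\lfloor K^{10}\rfloor,\quad \Lambda=N^{100}.$$
We write $A\prec B$ or $A=O(B)$ for $|A|\le\nu^CB$ with an absolute $C$. The sign $\lesssim$ denotes an ordinary constant. Only finitely many exponents occur. We choose $c$ so small that each $\nu^C$ is below $K^{1/100}$ and each power of $N$ that appears is below $k^{1/2}$. Note that $L\prec1$ and $\log k\prec1$.

Let $u$ be uniform in $I$, and put $\kappa=\sqrt u\,R$. Let $\mathcal W$ be the set of dual lattice vectors $p$ with $||p|^2-u|\le\Lambda$, and let $\theta_p$ be their polar angles. On $\mathbb C^{\mathcal W}$ put
$$D=\mathrm{diag}(|p|^2-u),\qquad e_m=\mathrm{diag}(e^{im\theta_p}).$$
The partial wave amplitudes at a point $r$ are
$$(X(r)^*f)_l=i^{|l|}\sum_{p\in\mathcal W}f_p\,e^{ip\cdot r-il\theta_p},\qquad |l|\le L+2 .$$
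In the bases of sines and cosines $X(r)$ is a real matrix, so we write $X^T$ for $X^*$.

Define the diagonal matrices $T$ and $\delta$ by $\pi T_l=\tan\delta_l=-J_l(\kappa)/Y_l(\kappa)$ for $|l|\le L$, and by zero otherwise. The model with $t$ disks is the real symmetric matrix
$$H_t=D+\sum_{j\le t}X(r_j)\,T\,X(r_j)^T .$$
The empty shell will be compared with
$$s_\Lambda(z)=\int_{-\Lambda}^\Lambda\frac{d\tau}{\tau-z}=i\pi-2\,\mathrm{artanh}(z/\Lambda),\qquad \mathrm{Im}\,z>0 .$$

We call $u$ *typical* if three conditions hold.

* **(T1)** The points of $\mathcal W$ lie on a strictly convex closed curve.
* **(T2)** $|\mathrm{tr}\,(D-z)^{-1}e_m-1_{m=0}s_\Lambda(z)|\le N^{-1/5}$ whenever $|m|\le5L$, $\mathrm{Im}\,z\ge N^{9/10}$ and $|z|\le N^{1/100}\mathrm{Im}\,z$.
* **(T3)** $|J_l(\kappa)Y_l(\kappa)|\ge\nu^{-7}$ for $|l|\le L$.

For typical $u$ we have $\|T\|\prec1$ and $|\mathcal W|\lesssim\Lambda$.

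### 2.2 Periodic orbit sums

**Lemma 1.** *The energy $u$ is typical with probability $1-o(1)$.*

*Proof.* Suppose that $|p-p'|^2>2\Lambda$ for all distinct points of $\mathcal W$. Then $p\cdot(p-p')>0$, so the points are the vertices of a convex polygon and (T1) holds. Otherwise some $p\in\mathcal W$ lies in a strip $|p\cdot\xi|\le2\Lambda$ with $0<|\xi|^2\le2\Lambda$. These strips contain $\lesssim k\Lambda^2$ relevant lattice points, and each point excludes an interval of $u$ of length $2\Lambda$. The total length is $o(|I|)$.

For (T3), let $w$ be $\kappa J_l'/J_l$ or $\kappa Y_l'/Y_l$. Then $dw/d\log\kappa=l^2-\kappa^2-w^2$. Each passage through $|w|>\nu^7/\pi$ takes a time $\lesssim\nu^{-7}$ in $\log\kappa$. By Sturm comparison there are $\lesssim\nu$ passages, while $\log\kappa$ ranges over a length $\gtrsim1/\nu$. The two choices of $w$ differ by $2/(\pi J_lY_l)$. Hence (T3) fails with probability $\lesssim L\nu^{-5}$.

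For (T2) we use the sum over the vectors $\rho$ of the period lattice,
$$\sum_p\frac{e^{ip\cdot x}}{|p|^2-z}=i\pi H_0^{(1)}(\sqrt z|x|)+P(x;z),\qquad P=i\pi\sum_{\rho\ne0}H^{(1)}_0(\sqrt z|x+\rho|).\tag2$$
For $|x|\le10L/k$, $|\tau|\le\Lambda$ and $1\le\eta\le\Lambda$ we claim that
$$\mathbb E_u|P(x;u+\tau+i\eta)|^2\prec1/\eta .\tag3$$

Dominate the average by a smooth one over $v=\sqrt{u+\tau}\in[k/2,2k]$. Each term of $P$ is $e^{iv|\rho|}$ times an amplitude whose $j$-th derivative is $\prec k^{-j}(k|\rho|)^{-1/2}e^{-\eta|\rho|/8k}$ for $j\le2$. Two integrations by parts give the pair $\rho,\rho'$ a factor $(1+k||\rho|-|\rho'||)^{-2}$.

Let $n_j$ count the $\rho\neq0$ with $j\le|\rho|^2<j+1$. Schur's test bounds the double sum by
$$O(k^{-1})\sum_jn_j^2(1+j)^{-1/2}e^{-\eta\sqrt j/16k}.$$
For a pair counted by $n_j^2$ we have $|a^2(m^2-m'^2)+b^2(n^2-n'^2)|\le1$. Each difference of squares determines the other up to a bounded number of values. By Cauchy–Schwarz, $\sum_{j\le h}n_j^2$ is at most a constant times the number of solutions of $m^2-m'^2=n^2-n'^2$ of size $\lesssim\sqrt h$. This number is $\lesssim h\log h$, and (3) follows.

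Now let $\mathcal D(\tau;x)$ be the sum of $e^{ip\cdot x}$ over the $p$ with $|p|^2-u$ between $0$ and $\tau$, minus $|\tau|J_0(\sqrt u|x|)$. Smooth the interval with the Poisson kernel of width $\eta$. The change has mean $\prec\eta$. By (2) and (3), the smoothed quantity has mean $\prec1+|\tau|\eta^{-1/2}$. Thus
$$\mathbb E_u|\mathcal D(\tau;x)|\prec(1+|\tau|)^{2/3},\qquad|\tau|\le\Lambda .\tag4$$

Taking angular Fourier coefficients in $x$ replaces $e^{ip\cdot x}$ by $e^{im\theta_p}J_m(|p||x|)$, up to a phase. Since $J_m(m)\gtrsim m^{-1/3}$, averaging over $|x|$ gives (4) also for the weights $e^{im\theta_p}$, $|m|\le5L$. Summation by parts bounds the supremum of the left side of (T2) by a quantity of mean $\prec N^{1/50-3/10}$. Markov's inequality finishes the proof. ∎

### 2.3 Truncating the determinant

The next lemma justifies a truncation of the KKR determinant, which Berry [18] introduced for the Sinai billiard.

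**Lemma 2.** *If the spectrum of $H_N$ converges in law to $\mathrm{Sine}_1$ along every sequence of typical energies, then so does $\Pi_u$, with $u$ and the centres both random.*

*Proof.* With probability $1-o(1)$ the centres are more than $20L/k$ apart. Put $\lambda=u+\tau$ with $\tau$ bounded. Let $S(\lambda)$ be $4\pi$ times the torus Green function, restricted to the $N$ circles and written in their Fourier bases.

Split $H^1$ into the functions vanishing on the circles and the single layer potentials. These subspaces are orthogonal for the form $\int|\nabla f|^2-\lambda|f|^2$. Counting negative directions gives, away from eigenvalues,
$$\mathcal N_{\rm torus}(\lambda)-\mathcal N_{\rm outside}(\lambda)-\mathcal N_{\rm inside}(\lambda)=n_-(S(\lambda)).\tag5$$
Here $\mathcal N$ counts levels below $\lambda$, and $n_-$ counts negative eigenvalues.

Write the kernel between disks $i$ and $j$, at displacement $r_i-r_j+x$, as
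$$-1_{i=j}\,\pi Y_0(\sqrt\lambda|x|)+\sum_{p\in\mathcal W}\frac{e^{ip\cdot(r_i-r_j)}e^{i\sqrt\lambda\,x\cdot p/|p|}}{|p|^2-\lambda}+Z_{ij}(x).\tag6$$
We claim that $\mathbb E|Z_{ij}(x)|\prec\Lambda^{-1/4}$ for $|x|\le10L/k$. Replacing $\sqrt\lambda\,p/|p|$ by $p$ costs $O(|\mathcal W|/k^2)$, so only the sum over $p\notin\mathcal W$ matters.

For $i\ne j$ this sum has mean square $\prec1/\Lambda$, by Parseval's identity. For $i=j$, replace $\lambda$ by $\lambda+i\eta$ in it, with $\eta=\Lambda^{3/4}$. The mean cost is $O(\eta/\Lambda)$. The full lattice sum is then $i\pi J_0-\pi Y_0$ up to a mean error $O(\eta^{-1/2})$, by (2) and (3). The sum over $\mathcal W$ is $i\pi J_0$ up to a mean error $O(\eta^{-1/3}+\eta/\Lambda)$, by (4). Subtracting proves the claim.

The function $Z_{ij}$ solves the Helmholtz equation in $|x|<10L/k$. Interior estimates therefore give the same mean bound for the suprema of $|Z_{ij}|$ and $R|\nabla Z_{ij}|$ on $|x|\le2R$. Equip the matrices with the weight $(1+|l|)^{1/2}$ on both sides. In this weighted norm the contribution of $Z$ has mean $\prec N^2\Lambda^{-1/4}=N^{-23}$.

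The first term of (6) is diagonal, with entries $-\pi J_lY_l(\sqrt\lambda R)$. Differentiating the kernel shows that $\kappa\,\partial_\kappa(J_lY_l)\prec1$. By (T3), there is thus no interior eigenvalue near $u$ with $|l|\le L$. For $|l|>L$ the ascending series give $-\pi J_lY_l\ge1/(2|l|)$ and $0<|J_l|\le2^{-|l|}$.

Also $\sum_{\mathcal W}||p|^2-\lambda|^{-1}\le N$ with probability $1-o(1)$. Expanding the plane waves in (6), we find that with probability $1-o(1)$
$$S(\lambda)=S^\flat(\tau)\oplus\mathrm{diag}(-\pi J_lY_l)_{|l|>L}+\text{error},$$
$$S^\flat(\tau)=\mathcal J\big(T^{-1}+\mathbf X^T(D-\tau)^{-1}\mathbf X\big)\mathcal J .$$
The error has weighted norm at most $N^{-20}$. Here $\mathcal J=\mathrm{diag}\,J_{|l|}(\kappa)$, and $\mathbf X$ collects the channels $|l|\le L$ of all the disks.

It remains to see that this error does not change $n_-$. At $\tau=iN^3$, (T2) and Parseval's identity give $\|\mathbf X^T(D-\tau)^{-1}\mathbf X-i\pi\|\le N^{-1/6}$ with probability $1-o(1)$. By (T3), $\|S^\flat(iN^3)^{-1}\|\prec1$.

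The function $-(S^\flat)^{-1}$ is a matrix Herglotz function. For a scalar Herglotz function $h$, the positive harmonic function $\mathrm{Re}\sqrt{h/i}$ is comparable to $|h|^{1/2}$. Apply the Poisson formula to it, and sum over matrix elements by polarization. This gives $\int\|S^\flat(\tau)^{-1}\|^{1/2}d\tau\prec N^5$ on bounded intervals. Hence $\|S^\flat(\tau)^{-1}\|\le N^{12}$ outside a set of $\tau$ of measure $o(1)$. For the remaining $\tau$ we have $n_-(S)=n_-(S^\flat)$ with probability $1-o(1)$.

Finally, the two Schur complements of a bordered matrix give
$$n_-(D-\tau)-n_-(H_N-\tau)=n_-(S^\flat(\tau))-n_-(T^{-1}),$$
where $T$ again acts on the channels $|l|\le L$ of all the disks. By (5), $\Pi_u$ and the spectrum of $H_N$ have the same counts between almost every finite set of endpoints, with probability tending to one along subsequences. This suffices for convergence in law. ∎

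From now until section 4.3, $u$ is fixed and typical.

## 3 Mean level density

### 3.1 Adding one disk

Put $G_t(z)=(H_t-z)^{-1}$, $\eta=|\mathrm{Im}\,z|$ and $g_t(r,r';z)=X(r)^TG_t(z)X(r')$. Formulas are written for $\mathrm{Im}\,z>0$, and are conjugated in the lower half plane. With $X=X(r_{t+1})$ and $g=X^TG_tX$,
$$G_{t+1}=G_t-G_tXQX^TG_t,\qquad Q=T(1+gT)^{-1}.\tag7$$
If $\mathrm{Im}\,g\ge1$, then $\|Q\|\le1$ and the derivatives of $Q$ in $g$ are bounded.

At $g=i\pi$ we have $Q=Q_+=\pi^{-1}e^{-i\delta}\sin\delta$. Put
$$q=\mathrm{tr}\,Q_+,\qquad\gamma=-\mathrm{Im}\,q=\pi^{-1}\sum_l\sin^2\delta_l .$$
The Wronskian gives
$$|\sin(\delta_1-\delta_0)|=\frac2{\pi\kappa|H_0^{(1)}(\kappa)H_1^{(1)}(\kappa)|}\gtrsim\frac1\nu ,\tag8$$
so $1/\gamma\prec1$.

For a uniform centre and any fixed matrix $B$,
$$\mathbb E\,XQ_+X^T=q,\qquad \mathbb E(X^*BX)_{ll'}=i^{|l|-|l'|}\,\mathrm{tr}\,Be_{l'-l},\tag9$$
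$$\mathbb E\|X^TBX-\mathbb EX^TBX\|^2\prec\|B\|^2_{HS}.\tag{10}$$
The bound (10) is Zygmund's argument [19]. By (T1), a nonzero vector has at most two representations $p-p'$, so each nonzero Fourier coefficient contains at most two entries of $B$. We shall also use the Ward identity $\eta G^*G=\mathrm{Im}\,G$ throughout.

By (7) and (9), a disk shifts $z$ by $-q$ on average. We therefore work on the rays
$$\Gamma_t=\{iK-(N-t)q+iy:\ 0\le y\le\Lambda/100\},$$
whose lowest points have height $K_t=K+(N-t)\gamma$. On these rays $|z|\prec\eta$. For fixed $\beta>0$,
$$\sum_{t'\le t}K_{t'}^{-1-\beta}\prec K_t^{-\beta},\qquad \sum_tK_t^{-1}\prec1 .$$

Two tools will be used repeatedly.

*Leaving the ray.* Let a holomorphic function with values in a Hilbert space be bounded by a power of $N$ within distance $\eta/4$ of a point of $\Gamma_t$. Suppose it is bounded by $d\ge1/N$ on the part of $\Gamma_t$ in this disk. At distance $\eta/\nu^2$ from the point, the circle has harmonic measure $\lesssim1/\nu$ in the slit disk. By the two-constants theorem the function is $\lesssim d$ there. Its $j$-th derivative is consequently $\prec d\eta^{-j}$.

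*Telescoping.* Let $z_0=z$, and let $z_1,\dots,z_J$ climb $\Gamma_t$ dyadically to its top. Then $J\prec1$ and
$$G(z)=\sum_{j\le J}\sqrt{\eta_j}\,G(z_j)B_j,\qquad B_j=\frac{z_j-z_{j+1}}{\sqrt{\eta_j}}G(z_{j+1})\ \ (j<J),\quad B_J=\eta_J^{-1/2}.\tag{11}$$

### 3.2 Density and directions

For $|m|,|m'|\le2L+4$ put
$$s_t^m(z)=\mathrm{tr}\,G_t(z)e_m,\qquad\Theta_{mm'}(z,w)=\mathrm{tr}\,G_t(z)e_mG_t(w)e_{-m'},\qquad\varepsilon_t=K_t^{-1}+N^{-1/5}.$$

**Lemma 3.** *Outside an event of probability smaller than any power of $1/N$, the following bounds hold for all $t$. For $z\in\Gamma_t$,*
$$s^m_t(z)-1_{m=0}s_\Lambda(z)\prec\varepsilon_t .\tag{12}$$
*For $(m,m')\ne(0,0)$ and $z,w\in\Gamma_t\cup\bar\Gamma_t$,*
$$\Theta_{mm'}(z,w)\prec\varepsilon_t/K_t+1/N.\tag{13}$$
*The term $1/N$ is absent if $z,w$ lie in the same half plane.*

*Proof.* We use induction on $t$, and stop all martingales when a bound first fails. Follow $s^m$ (case $j=1$) or $\Theta_{mm'}$ (case $j=2$) along the rays with the heights $y$ fixed.

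The perturbation has rank $\prec1$, so the increment is always $\prec K_t^{-j}$. By (7), it is a function of blocks $X^TBX$, where $B$ is a product of $h$ resolvents and some $e_m$. After multiplication by $K_t^{h-1}$, each block has mean $\prec1$ and variance $\prec1/K_t$. The mean of $g$ is within $1/10$ of $i\pi$.

Use Taylor's formula within unit distance of the means, and the rank bound elsewhere. The increment then has conditional variance $\prec K_t^{-2j-1}$. Its conditional mean equals its value at the means of the blocks, up to $O(K_t^{-j-1})$. Freedman's inequality [22] bounds the martingale part by $O(K_t^{-j})$. The failure probability is small enough for a union bound over a fine net of heights.

At the means, $Q=Q_++O(\varepsilon_t+\eta/\Lambda)$. Consider a term in which one resolvent is changed. With $Q_+$ in place of $Q$, it equals $-q$ times the derivative in that spectral parameter. The motion of the ray cancels it up to $O(K_t^{-j-1})$.

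For $s^m$, the remaining drift is $Q-Q_+$ multiplied by entries $\Theta_{mm'}(z,z)$. These are $\prec\min(\varepsilon_t/K_t,1/\eta)$, also for $m=m'=0$ by differentiating (12). The drift is therefore $\prec\varepsilon_t^2/K_t+1/\Lambda$. Summing and using (T2) gives (12). The inductive constants enter only through a term of order $\varepsilon_t^2$, so the induction closes.

The entries $\Theta_{m0}$ and $\Theta_{0m}$ are divided differences of $s^{\pm m}$, and (13) follows for them from (12). Let $\Theta_t$ be the matrix of the entries with $m,m'\ne0$. By (9), the term in which both resolvents are changed contributes
$$\sum_n\mu_n\Theta_{mn}\Theta_{nm'},\qquad\mu_n=\sum_lQ_lQ'_{l-n},$$
where $Q,Q'$ are $Q_+$ or its conjugate. The term $n=0$ and the errors from $Q-Q_+$ are $\prec\varepsilon_t/K_t^2$.

We have $\sum|Q_l|^2=\gamma/\pi$, and $Q_l$ vanishes for $|l|>L$. Thus, for $n\ne0$,
$$|\mu_n|\le\frac\gamma\pi-\frac12\sum_l(|Q_l|-|Q_{l-n}|)^2\le(1-\omega)\frac\gamma\pi,\qquad\omega=\frac1{2(2L+1)^2}.$$

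At $t=0$ all entries are divided differences of $s_0^{m-m'}$, which (T2) controls. For opposite half planes we obtain
$$\|\Theta_t\|\le\frac\pi{\gamma N}+(1-\omega)\frac\gamma\pi\sum_{t'<t}\|\Theta_{t'}\|^2+\xi_t,\qquad\xi_t=\nu^C\varepsilon_t/K_t .$$
The sequence $\beta_t=\pi/[\gamma(N-(1-\omega/2)t)]$ satisfies
$$\beta_{t+1}-\beta_t\ge(1-\omega/2)(\gamma/\pi)\beta_t^2 .$$
Moreover $(1-\omega)(\beta+2\xi)^2\le(1-\omega/2)\beta^2+12\xi^2/\omega$, and $\sum_{t'<t}\xi_{t'}^2\prec\varepsilon_t\xi_t$. Induction gives $\|\Theta_t\|\le\beta_t+2\xi_t$, and $\beta_t\prec1/N$. For equal half planes the term $\pi/(\gamma N)$ is absent, and we take $\beta_t=0$. ∎

### 3.3 Excluding resonant disks

We call $r$ *good at time $t$* if $\|g_t(r,r;z)-i\pi\|\le1$ on all of $\Gamma_t$. The bound then holds with $2$ on $\Gamma_{t+1}$. For good points, (11) gives
$$\|B_jX(r)\|\prec1,\qquad\|g_t(r,r';z)\|\prec1 .$$

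To verify that $r$ is good, it suffices to check the bound $1/2$ at the $O(1)$ heights $y=K(1.01^j-1)$. This follows from the resolvent and Ward identities. Given the bounds of Lemma 3, Chebyshev's inequality and (10) show that a new centre is bad with conditional probability $\prec1/K_t$. Hence, in $L^2$ over $r_{t+1}$,
$$1_{\rm good}\,Q-Q_+\prec K_t^{-1/2}+\varepsilon_t+\eta/\Lambda .\tag{14}$$

The probabilities $1/K_t$ do not have a small sum, so we need a better bound. Let $\mathcal E_t$ be the event that the bounds of Lemma 3 hold up to time $t$ and that $r_{t'+1}$ is good at time $t'$ for all $t'<t$.

**Lemma 4.** $\mathbb P(\mathcal E_N^c)\le K^{-150}$.

*Proof.* We first show that, for independent uniform $r,r'$ and $z\in\Gamma_0$,
$$\mathbb E\|g_0(r,r';z)\|^6\prec N^{-5/2}.\tag{15}$$
This uses an incidence argument of Bombieri and Bourgain [20]. Consider $n$ curves such that any two meet in at most two points, and at most two pass through any two given points. For $j\ge2$, the number of points lying on at least $j$ of them is $\lesssim n^2/j^3+n/j$ [21]. This applies to translates of the curve in (T1).

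Take $h$ points of $\mathcal W$, and let $\varrho(\xi)\lesssim h$ count the representations of $\xi$ as a sum of three of them. A nonzero sum of two points has at most two representations. Apply the incidence bound to the translates by such sums. Apart from the $h$ points themselves, $\lesssim h^4/j^3$ vectors have $\varrho\ge j$. Since $\sum\varrho=h^3$, splitting at $j=\sqrt h$ gives $\sum\varrho^2\lesssim h^{7/2}$.

By (T2), a dyadic shell $||p|^2-u-z|\asymp h$ contains $\lesssim h$ points, and $h\ge K_0\ge\gamma N$. Its contribution to an entry of $g_0$ has sixth moment $\lesssim h^{-6}h^{7/2}$. This proves (15).

Now define
$$\psi_t=\sup_{z\in\Gamma_t}\mathbb E\big[\|g_t(r,r';z)\|^{1000};\ \mathcal E_t,\ r\text{ and }r'\text{ good at time }t\big],$$
$$\pi_t=\mathbb P(\mathcal E_t,\ r\text{ bad at some time}\le t).$$
Follow $g_t(r,r')$ and $g_t(r,r)$ along the rays. Stop when a test point becomes bad or $\mathcal E_t$ fails, and omit a step made by a bad disk. The increment consists of the shift in $z$, which is $\prec1/K_t$, and the term
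$$-1_{\rm good}\,g_t(r,r_{t+1})\,Q\,g_t(r_{t+1},r').$$

By (10), each outer factor has conditional fourth moment $\prec\eta^{-2}$. By (9) and (14), the increment has conditional mean $\prec K_t^{-6/5}$ and conditional variance $\prec K_t^{-2}$.

All factors are $\prec1$. On the diagonal, the 1000th moment of the increment is therefore $\prec K_t^{-1000}+\psi_t$. Off the diagonal we can first integrate over $r'$, which improves this to $K_t^{-1000}+K_t^{-2}\psi_t$.

We apply the martingale form of Rosenthal's inequality [23]. It bounds the $p$-th moment of the maximum of a martingale by the $(p/2)$-th moment of its total conditional variance plus the $p$-th moments of its increments. Initially $\|g_0(r,r)-i\pi\|\le1/4$, by (T2). With (15) we get
$$\pi_t\prec K_t^{-200}+\sum_{t'<t}\psi_{t'},$$
$$\psi_t\prec N^{-5/2}+K_t^{-200}+\sum_{t'<t}K_{t'}^{-2}\psi_{t'}+K_t^{-2}\pi_t .$$
The last term covers the case that one test point was bad earlier. There we use the fourth moment bound in the other point.

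Since $\sum K_t^{-2}\prec1/K$, Gronwall's inequality yields $\sum_{t'\le t}\psi_{t'}\prec N^{-3/2}+K_t^{-199}$. Thus $\sum_t\pi_t\prec N^{-1/2}+K^{-198}$. The centre $r_{t+1}$ is itself an independent test point at time $t$, so the lemma follows. ∎

## 4 Level statistics

### 4.1 Tagged disks

Let $t_*=N-\lfloor N^{1/10}\rfloor$ and $K_*=K_{t_*}$, so that $K_*$ equals $K^{1000}$ up to powers of $\nu$. We tag the $M$ disks with $t_*-M<i\le t_*$. For each of them put
$$V=X(r_i)(\cos\delta)^{-1},\qquad W(z)=V^TG_t(z)V-\pi^2T .$$
We compare these with a matrix $V$ of independent standard real Gaussian entries, for which we put $W=V^TG_tV$. Let $\langle\cdot\rangle$ denote the average over the tagged disks *minus* the Gaussian expectation.

We need the first two moments of $W$, and these do not obey closed equations. We therefore enlarge the family of observables.

A *diagram* has two or four slots, each carrying a column $v$ of $V$ in the real basis. Some slots are joined in *pairs*, and the others are *legs*. Each pair and each leg has its own parameter $z\in\Gamma_t\cup\bar\Gamma_t$, at height $y=\eta-K_t$ along the ray. The value of the diagram is the tensor
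$$\Psi=\Big\langle\prod_{\rm pairs}\frac{W_{ll'}(z)}{1+y/K_*}\ \bigotimes_{\rm legs}\sqrt\eta\,G_t(z)v\Big\rangle .$$

Its norm is the root mean square of its Euclidean length on $\mathcal E_t$. Let $d_0(t)$ be the supremum of the norms of diagrams without legs, and $d_+(t)$ the supremum for diagrams with legs. Replace either by $1/N$ if it is smaller, and put $d=d_0+d_+$. By the first tool of section 3.1, parameters may be moved slightly off the rays, and each derivative costs $O(1/K_t)$.

**Lemma 5.** *After removing from each $\mathcal E_t$, $t\ge t_*$, one event of probability at most $K^{-150}$ that depends only on $r_1,\dots,r_{t_*}$, we have $d(N)\prec M^{-1/2}$.*

*Proof. Initial values.* Let $\mathbf g(z)$ be the matrix of blocks $g_{t_*-M}(r_i,r_j;z)$ over the tagged disks. By (10) and (12), the $L^2$ norm of $\mathbf g-s_\Lambda$ on $\Gamma_{t_*}$ is $\prec MK_*^{-1/2}$. Its derivative is smaller by a factor $O(1/\eta)$. Integrating along the ray gives $\sup\|\mathbf g-s_\Lambda\|\le K^{-100}$ outside an event of probability at most $K^{-150}$. This is the event we remove.

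Inserting the tagged disks turns $\mathbf g$ into $\mathbf g(1+T\mathbf g)^{-1}$. We have
$$i\pi(1+i\pi T)^{-1}=\cos\delta\,(i\pi+\pi^2T)\cos\delta .\tag{16}$$
It follows that $W=i\pi+O(K^{-100}+\eta/\Lambda)$, and that $V_i^TG_{t_*}V_j\prec K^{-100}$ for $i\ne j$. The Gaussian $W$ equals $i\pi+O(K_*^{-1/2}+\eta/\Lambda)$ in every fixed $L^p$. The weights $(1+y/K_*)^{-1}$ make the terms $\eta/\Lambda$ negligible, so $d_0(t_*)\prec K^{-100}$.

For a diagram with legs, we bound the two averages separately. Their squared lengths are averages over two copies $V,V'$, with a factor $v^T(\mathrm{Im}\,G)v'$ for each leg. There are at least two legs. The tagged average therefore gives $O(1/M+K^{-200})$, and the Gaussian one gives $O(1/K_*)$. Hence $d(t_*)\prec M^{-1/2}$.

*Contractions.* Let $t\ge t_*$ and $X=X(r_{t+1})$. Call a slot *contracted* if it contributes the number $v^TG_t(z)x$, with $x$ a column of $X$. We claim that a diagram with $h$ contracted slots has norm
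$$\prec K_t^{-1/2}d\quad(h=1),\qquad\prec K_t^{-1}d\quad(h=2,3),\qquad\prec K_t^{-1}d_+\quad(h=4).\tag{17}$$
The norm now includes the average over $r_{t+1}$. For $h\ge3$ it is restricted to good $r_{t+1}$.

The case $h=1$ follows from $\|\mathbb Exx^T\|\le2$. For $h\ge3$, (11) turns all but two of the contracted slots into legs, paired with vectors $B_jx$ of length $\prec1$. So consider the last two slots, with parameters $z,w$.

By (10), their fluctuating part is bounded by $O(1/K_t)$ times a diagram with two more legs. By (9), their mean is a combination of terms $v^TG(z)e_mG(w)v'$.

* For $m=0$ this is an entry of $(W(z)-W(w))/(z-w)$. It is bounded by $O(1/K_t)$ times the supremum over diagrams with one more pair. The weight causes no loss, because $K_*\ge K_t$.
* For $m\ne0$ apply (11) on both sides. We get two legs paired with $B_je_mB'_{j'}$. Since $K_t\le N^{1/5}$, (13) and the Ward identity give $\|B_je_mB'_{j'}\|_{HS}\prec1/K_t$. If one factor is $B_J$, the same bound follows from $\|B_J\|\lesssim\Lambda^{-1/2}$.

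When $h=4$, two legs remain in all cases. This proves (17).

*One step.* Fix a diagram at time $t+1$, and restrict to good $r_{t+1}$. By (7) its value is $\sum_S\Psi^S$, where $S$ is the set of pairs and legs in which $G_t$ is replaced by $-G_tXQX^TG_t$.

A replaced pair gives two contracted slots. A replaced leg gives one contracted slot, multiplied by the bounded operator $\sqrt\eta\,G_tXQ$. By (17), $\Psi^S\prec K_t^{-1/2}d$ if $S$ is a single leg, and $\Psi^S\prec K_t^{-1}d$ for all other nonempty $S$.

Expand the squared norm. If a replaced leg meets an unreplaced one in an inner product, move the operator across. By the Ward identity the unreplaced leg becomes $X^T(\mathrm{Im}\,G_t)v$, so it too is contracted. It follows that all inner products other than $|\Psi^\emptyset|^2$ are $\prec K_t^{-3/2}d^2$, with three exceptions.

1. The product of $\Psi^\emptyset$ and $\Psi^S$, where $S$ consists of two pairs. This occurs only without legs, and it is $\prec K_t^{-1}d_0d_+$.

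2. The product of $\Psi^\emptyset$ and $\Psi^S$, where $S$ is one pair. By (9), (14) and (17), the conditional mean of $\Psi^S$ is $-q\,\partial_z\Psi^\emptyset$, with an error of norm $\prec K_t^{-3/2}d$. The weight of the pair absorbs the term $\eta/\Lambda$ in (14).

3. The combination $|\Psi^\emptyset+\Psi^S|^2-|\Psi^\emptyset|^2$, where $S$ is one leg. Summing over the other legs gives a matrix $\varrho\ge0$ with $|\Psi^\emptyset|^2=\mathrm{Im\,tr}\,\varrho G_t(z)$. The combination equals $-\mathrm{Im\,tr}(QX^TG_t\varrho G_tX)$. The trace norm of $G_t\varrho G_t$ is at most $|\Psi^\emptyset|^2/\eta$. By (9), (10) and (14), its conditional mean is $-\mathrm{Im}(q\,\mathrm{tr}\,\varrho G_t^2)+O(K_t^{-3/2}|\Psi^\emptyset|^2)$.

The main terms in 2 and 3 form the first variation of $|\Psi^\emptyset|^2$ under $z\mapsto z-q$. This shift carries $\Gamma_{t+1}$ to $\Gamma_t$, and its second order remainder is $\prec K_t^{-2}d^2$. Thus
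$$d_+(t+1)^2\le d_+(t)^2+O(K_t^{-3/2}d^2),$$
$$d_0(t+1)^2\le d_0(t)^2+O(K_t^{-3/2}d^2+K_t^{-1}d_0d_+).$$
Sum over $t$ and take maxima over time. We obtain
$$d_+^2\prec M^{-1}+K^{-1/2}d^2,\qquad d_0^2\prec M^{-1}+K^{-1/2}d^2+d_+^2 .$$
The terms $K^{-1/2}d^2$ can be absorbed, and the lemma follows. ∎

Now put $G=G_N$ and $s(z)=\mathrm{tr}\,G(z)$, and let $z,w$ lie in a fixed compact subset of $\mathbb C\setminus\mathbb R$. With $\zeta=iK\in\Gamma_N$,
$$G(z)=G(\zeta)+(z-\zeta)G(\zeta)^2+(z-\zeta)^2G(\zeta)G(z)G(\zeta).$$
Inside $W(z)$, the first two terms give a pair and its derivative. The last gives two legs paired with $(z-\zeta)^2G(z)/K$. This matrix has Hilbert–Schmidt norm $\lesssim K^{3/2}$. Hence, in $L^2(\mathcal E_N)$,
$$\langle W_{l_1l_2}(z)\rangle,\quad\langle W_{l_1l_2}(z)W_{l_3l_4}(w)\rangle\ \prec K^3M^{-1/2}\lesssim K^{-2}.\tag{18}$$
The comparison thus holds on the scale of the mean level spacing.

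### 4.2 Moving a disk

Let $\partial_i$ be $u^{-1/2}$ times the derivative in the first coordinate of $r_i$. It multiplies plane waves by $i\cos\theta_p+O(\Lambda/k^2)$. Hence $\partial_iX=XA$ on the channels $|l|\le L+1$. Here $A$ is real antisymmetric, with entries $\pm1/2$ between neighbouring values of $l$. We omit errors bounded by a power of $N$ times $k^{-2}$, which are negligible below.

For $\Delta(z)=\det(H_N-z)$ and $U=X^TG(z)X=\cos\delta\,(W+\pi^2T)\cos\delta$, we find
$$\partial_i\log\Delta=\mathrm{tr}\,[A,T]U,\qquad\partial_i^2\log\Delta=\mathrm{tr}\,[A,[A,T]]U-\mathrm{tr}\big(([A,T]U)^2\big).\tag{19}$$
The symmetric matrix $F=\cos\delta\,[A,T]\cos\delta$ has entries $A_{ll'}\sin(\delta_{l'}-\delta_l)/\pi$. Therefore $\mathrm{tr}\,F=\mathrm{tr}\,FT=0$ and $\partial_i\log\Delta=\mathrm{tr}\,FW$. Moreover
$$\sigma^2:=\mathrm{tr}\,F^2=\frac1{2\pi^2}\sum_l\sin^2(\delta_{l+1}-\delta_l).$$
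This is proportional to the transport cross section of a disk. By (8), $\sigma^{-2}\prec1$.

Let $\varphi(s)$ be the value of the second expression in (19) when $W$ is the scalar $s$. It is a quadratic polynomial with leading coefficient $-\sigma^2$. By (16), $\varphi(\pm i\pi)$ is the second derivative at $x=0$ of
$$\log\det(1\pm i\pi e^{xA}Te^{-xA}).$$
This determinant does not depend on $x$. Thus $\varphi(s)=-\sigma^2(s^2+\pi^2)$.

We now apply (18) and Wick's rule. Note that $\partial_is(w)=-\partial_w\partial_i\log\Delta(w)$, and that (18) can be differentiated by Cauchy's formula. Up to errors $O(K^{-2})$ in $L^2(\mathcal E_N)$,
$$\frac1M\sum_i\partial_i^2\log\Delta(z)=-\sigma^2\big(s(z)^2+s'(z)+\pi^2\big),\tag{20}$$
$$\frac1M\sum_i\partial_i\log\Delta(z)\,\partial_is(w)=-2\sigma^2\,\mathrm{tr}\,G(z)G(w)^2 .\tag{21}$$
The sums run over the tagged disks.

To integrate by parts we need a cutoff, since (20) and (21) say nothing outside $\mathcal E_N$. Let $G^{(i)}$ be the resolvent with disk $i$ omitted, and put $g^{(i)}=X(r_i)^TG^{(i)}(iK)X(r_i)$. Let $\chi_i$ be a Lipschitz function of $\|g^{(i)}-i\pi\|$, equal to one below $2$ and to zero above $2.1$.

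By Lemma 4 and the symmetry between the disks, $\mathbb P(\chi_i\ne1)\le K^{-150}$. By (10) and Lemma 3, $\mathbb E\|\partial_ig^{(i)}\|^2\prec1$. Hence $\mathbb E|\partial_i\chi_i|\prec K^{-75}$. On the support of $\chi_i$ we have $U(iK)\prec1$. The resolvent identity then gives $U(z),U'(z)\prec K$.

Let $\Phi$ be a bounded smooth function, with bounded gradient, of finitely many values $s(w_j)$. We include the conjugates $s(\bar w_j)$ among these values, and write $\Phi_j$ for the Wirtinger derivatives. Since $r_i$ is uniform on the torus,
$$\frac1{M\sigma^2}\sum_i\mathbb E\,\partial_i\big(\chi_i\,\Phi\,\partial_i\log\Delta(z)\big)=0 .$$

The terms containing $\partial_i\chi_i$ are negligible. On the event that $\mathcal E_N$ holds and all $\chi_i=1$, we insert (20) and (21). The complement has probability $\lesssim MK^{-150}$. There the remaining terms are $\prec K^2$. So are the right sides of (20) and (21), outside the negligible event of Lemma 3. We conclude that
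$$\mathbb E\Big[\big(s(z)^2+s'(z)+\pi^2\big)\Phi+2\sum_j\Phi_j\,\partial_{w_j}\frac{s(z)-s(w_j)}{z-w_j}\Big]\longrightarrow0 .\tag{22}$$
All reference to the disks has disappeared.

### 4.3 The limit

We use the following result of Bourgade and Huang [13, Theorem 1.5], stated for $\beta=1$ and rescaled to unit density.

*Let $s$ be a random Herglotz function whose representing measure is a locally finite sum of unit point masses, with repetitions allowed. Suppose that $s(w)$ has all moments for nonreal $w$. Suppose also that the left side of (22) vanishes for every product $\Phi=\prod_js(w_j)$, including the empty one, and all nonreal $z,w_j$. Then the poles of $s$ form the $\mathrm{Sine}_1$ process.*

We first establish tightness and moments. In (22) take $\Phi=\bar s^2\psi$, where $s=s(z)$ and
$$\psi=\frac{(1+|s|^2)^n}{(1+|s|^2/B)^{n+2}},\qquad B\ge1 .$$
The traces of products of two or three resolvents at $z,\bar z$ are $\lesssim|s|$. Also $|\nabla\Phi|\lesssim|s|\psi$, uniformly in $B$. Hence
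$$\mathbb E|s|^4\psi\lesssim\mathbb E(1+|s|^3)\psi+o(1).$$
It follows that $\limsup\mathbb E|s|^4\psi\le C(n,z)$, independently of $B$.

The case $n=0$ gives tightness of $s(z)$, and so of the Herglotz functions $s$ in the locally uniform topology. Letting $B\to\infty$ shows that every subsequential limit has all moments. The representing measures converge vaguely, so the limit is again generated by unit masses.

Equation (22) passes to the limit for compactly supported $\Phi$, with $s(z)$ included among the arguments. Dominated convergence extends it to products. The quoted theorem now shows that the spectrum of $H_N$ converges to $\mathrm{Sine}_1$. By Lemmas 1 and 2, so does $\Pi_u$, with both $u$ and the centres random.

To pass to individual configurations, let $f_h$ be the average of $f$ over translations in $[0,h]$. The averages of $f(\Pi_u)$ and $f_h(\Pi_u)$ over $I$ differ by $\lesssim h/|I|$. Thus the upper limit of the mean absolute error in (1) is at most
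$$\mathbb E\big|f_h(\mathrm{Sine}_1)-\mathbb Ef(\mathrm{Sine}_1)\big| .$$
The $\mathrm{Sine}_1$ process is ergodic, because its cluster functions decay [24]. This quantity therefore tends to zero as $h\to\infty$, which proves (1).

For the spacings, divide the torus into cells of side $\asymp k^{-1/3}$ and discard the $\lesssim N$ cells that meet a disk. Dirichlet bracketing, together with comparison to the empty torus, gives for every configuration
$$\mathcal N_{\rm outside}(\lambda)=\lambda+O(Nk^{4/3}),\qquad\lambda\asymp k^2 .$$
So the mean number of points of $\Pi_u$ in a bounded interval converges to its length. Combined with convergence in law, this makes the counts uniformly integrable.

By truncation, (1) then extends to
$$f(\Pi_u)=\sum_jf_1(\lambda_j-u)f_2(\lambda_{j+1}-\lambda_j)$$
for continuous, compactly supported $f_1,f_2$. Taking $\int f_1=1$ gives the convergence of the spacing distribution. The theorem is proved. ∎

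## 5 Discussion

GOE statistics holds uniformly from the diffractive regime of [1] into the semiclassical regime $kR\to\infty$. The disks enter the argument through two numbers. The total cross section, proportional to $\gamma$, sets the speed at which the resolvent is carried towards the real axis. The transport cross section, proportional to $\sigma^2$, sets the rate of level diffusion and cancels from the loop equations.

The result has limits. We have not tried to optimize $c$, and the value given by the proof is very small. The gas of disks is dilute, with a mean free path much longer than the torus. The billiard also changes with $k$, so the conjecture of [2] for one fixed Sinai billiard is not settled here. Reaching a mean free path comparable to the torus would require a replacement for (T1) and for the truncation of section 2.3.
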